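# Polynomial-time codes with the optimal $O(\sqrt{V/n})$ gap to capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every discrete memoryless channel we construct codes of block length $O(1/\delta^2)$ at gap $\delta$ to capacity, with polynomial-time encoding, decoding and randomized construction. At block length $n$ and error probability $\varepsilon\ge 1/n$, the gap is at most $\kappa\sqrt{V\log(1/\varepsilon)/n}$, where $V$ is the channel dispersion and $\kappa$ is an absolute constant. This matches the information-theoretic limit up to a universal factor. Previous efficient codes needed block length $\delta^{-2-\alpha}$, even for the binary symmetric channel. The same result holds for linear compression with side information, where $V$ is the varentropy.

## 1. Introduction

Logarithms are base two. Consider a discrete memoryless channel (DMC) of capacity $I$. Its *dispersion* $V$ is the least variance of the information density over capacity-achieving inputs. For a binary-input symmetric channel, this is the varentropy $\operatorname{Var}(-\log P(X|Y))$. For $V>0$ and fixed $\varepsilon<1/2$, the best code of length $n$ and error probability $\varepsilon$ carries

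$$nI-\sqrt{nV}\,\Phi^{-1}(1-\varepsilon)+O(\log n)$$

bits, where $\Phi$ is the normal distribution function [14, 13]. If $\varepsilon\to0$ subexponentially, the optimal loss from $nI$ is asymptotic to $\sqrt{2nV\ln(1/\varepsilon)}$ [3]. Thus gap $\delta$ requires length $\Omega(1/\delta^2)$. The codes attaining these limits have no known efficient decoder, apart from special cases such as erasure channels.

### Previous results

Arıkan's polar codes [1] achieve capacity efficiently. Guruswami and Xia [8] and Hassani, Alishahi and Urbanke [9] showed that length $O(\delta^{-\mu})$ suffices for a finite $\mu$. The bound on $\mu$ was improved to $4.714$ in [12] and to $4.63$ in [16].

Large kernels give $\mu=2+\alpha$ for every fixed $\alpha>0$. This was proved for the erasure channel by Fazeli, Hassani, Mondelli and Vardy [5], for binary-input symmetric channels by Guruswami, Riazanov and Ye [7], and for all DMCs by Wang and Duursma [15]. To my knowledge these are the best previous bounds for polynomial-time decoding on general channels. They do not reach $\alpha=0$: the kernels in [7] have size $\exp(\Omega(\alpha^{-1.01}))$ and are decoded by brute force.

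### New results

**Theorem 1.** There are absolute constants $\kappa,D$ with the following property. For every DMC of capacity $I$ and dispersion $V>0$, every sufficiently large $n$, and every $\varepsilon\in[1/n,1/2]$, there is a code of length $n$ and average error probability at most $\varepsilon$ that carries at least

$$nI-\kappa\sqrt{nV\log(1/\varepsilon)}$$

bits. Encoding and decoding take time $n^D$. A randomized algorithm constructs the code in time $n^D$ with success probability at least $0.9$. If $V=0$, the statement holds with any fixed positive number in place of $V$.

We deduce this from a theorem on compression. A *source* is a pair $(X,Y)$ with $X\in\mathbb F_2^b$ and $Y$ finite-valued. Put $\iota=-\log P(X|Y)$ and $H=\mathbb E\iota$. Call the source *$(v,t_0)$-regular*, for $v,t_0>0$, if

$$\ln\mathbb E e^{t(\iota-H)}\le vt^2\qquad(|t|\le t_0).$$

A fixed source of varentropy $V>0$ is $(V,t_0)$-regular for some $t_0$.

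**Theorem 2.** Let $n\ge n_0(v,t_0)$ and $\varepsilon\in[1/n,1/2]$. Consider a $(v,t_0)$-regular source with $b\le\log n$, given by a rational table of at most $n^2$ bits. There is an $\mathbb F_2$-linear map with at most

$$nH+\kappa\sqrt{nv\log(1/\varepsilon)}$$

output bits such that, for $n$ independent samples, $X^n$ can be recovered from its image and $Y^n$ with error probability at most $\varepsilon$. The complexity guarantees are those of Theorem 1.

For $\varepsilon\le1/4$, the loss in Theorem 1 is optimal up to an absolute factor. We do not obtain the exact constant of the normal approximation. The constants $\kappa,D,n_0$ are large, and the codes of [7, 15] are faster and reach smaller error probabilities.

### The idea

Suppose a block is decoded in successive pieces, with varentropies $V_1,V_2,\dots$. Arıkan [2] proved that the polar transform does not increase $\sum_jV_j$. The redundancy needed to decode the pieces one at a time, however, is governed by $\sum_j\sqrt{V_j}$. We want this sum to stay of order $\sqrt{nV}$ while every piece remains computationally tractable.

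Call the pieces *lanes*. Let lane $j$ have information content $t_j+\xi_j$, where $t_j$ is its mean. Reveal one random parity of each lane per time step, starting lane $j$ at time $j\Delta-t_j$. It then becomes determined near time $j\Delta+\xi_j$.

If $\xi_j$ varies slowly with $j$, the lanes become determined in order. At any step, the bits of earlier lanes are known, the bits of later lanes are uniform, and at most one bit is in between. The information in step $\tau$ fluctuates by about $\xi_{\tau/\Delta}/\Delta$. So each lane is replaced by $\Delta$ simple steps, each with $1/\Delta$ of its standard deviation, and the sum of standard deviations is nearly preserved. We merge many independent copies to form new lanes and repeat. The errors introduced at successive levels form a geometric series.

Successive decoding comes from [1], and recursive random hashing from [5, 7, 15]. Staggered arrangements were used for a different purpose in universal polar codes [10]. Lemma 5 borrows the idea of low-rank stabilizer approximation [4].

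## 2. Reduction and parameters

The letters $C,c$ denote positive absolute constants that may change from line to line. We prove the following.

**Proposition 3.** Let $n\ge n_0(v,t_0)$ and $n^{-7}\le\varepsilon\le1/2$. Let the source be $(v,t_0)$-regular, with $b\le3\log n$ and table size at most $n^6$. For some $N\in[n/2,n]$, a randomized polynomial-time algorithm outputs a linear map on $N$ symbols with at most $NH+C\sqrt{Nv\log(1/\varepsilon)}$ output bits, together with a polynomial-time decoder. The error probability, averaged over the construction, is at most $\varepsilon$.

*Proof of Theorem 2.* Apply Proposition 3 repeatedly to the symbols not yet covered, with error $2^{-i}\varepsilon/20$ in round $i$. Stop when fewer than $n^{1/3}$ symbols remain, and send those uncompressed. Round $i$ covers at most $2^{1-i}n$ symbols, so the redundancies sum to at most $C\sqrt{nv\log(1/\varepsilon)}$. The averaged error is at most $\varepsilon/20$. Apply Markov's inequality. ∎

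*Proof of Theorem 1.* We use Gallager's mapping [6]. Take $b=\lfloor\log n\rfloor$ and a capacity-achieving input law attaining $V$. Map a uniform $X\in\mathbb F_2^b$ to a channel input whose law has the same support and is within $O(1/n)$ of that law. Let $Y$ be the output. Transition probabilities may be rounded to $O(\log n)$ bits, which changes block probabilities by $O(n^{-3})$.

Here $b-\iota$ is the information density. It is bounded uniformly in $n$, has mean $I-O(1/n)$, and has variance $V+o(1)$. So the source is $(V,t_0)$-regular with $t_0$ independent of $n$. If $V=0$, any fixed $v>0$ works.

Use as the code the coset of the kernel of the compression map that contains a uniformly random vector. Its dimension is at least $nI-C\sqrt{nV\log(1/\varepsilon)}$, and encoding is linear algebra. Its error probability, averaged over the construction, is that of the source code. Apply Markov's inequality again. ∎

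### Parameters

Let $A$ be a large absolute constant, a power of two. **The constants $C,c$ never depend on $A$.** We always assume that $n$ is large in terms of $A,v,t_0$. Exponents of running times may depend on $A$.

Let $\lambda$ be the power of two in $[\log n,2\log n)$, and set

$$w=A\lambda,\qquad \Delta=Aw,\qquad k=A\Delta,\qquad L=k\Delta,\qquad K_\rho=A^{\rho/2}.$$

Then

$$\Delta^2/k=w,\qquad \sqrt L\,K_{\rho-1}=\Delta K_\rho. \tag{1}$$

Let $\ell$ be the power of two in $(\Delta^2/2v,\Delta^2/v]$. Put $N_\rho=\ell L^\rho$, and let $R$ be the largest integer with $N_R\le n$. Then $R=\Theta(\log n/\log\log n)$.

A quantity is *negligible* if it is at most $n^C2^{-cw}$. By the choice of $A$, negligible quantities are smaller than any fixed inverse power of $n$ that we need.

A *period* is a set of $\Delta$ consecutive integers. We use the function

$$\varphi(z)=(2^{|z|/8}-1)^2.$$

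It is superadditive on $[0,\infty)$. It satisfies $z^2\le C\varphi(z)$, and $\varphi(sz)\le s^2\varphi(z)$ for $0\le s\le1$. Since $e^{tz}-1-tz\le Ct^2\varphi(z)$ for $|t|\le c$, every random variable $Z$ satisfies

$$\ln\mathbb E e^{t(Z-\mathbb EZ)}\le Ct^2\,\mathbb E\varphi(Z)\qquad(|t|\le c). \tag{2}$$

## 3. Two tools

For a law $q$ on $\mathbb F_2^g$, expand the unit vector $\sqrt q$ either in the standard basis or in the orthonormal basis of characters. Define $\operatorname{cost}(q)$ to be the smaller of the two values of $\sum|\text{coefficient}|^{3/2}$. The cost is at least 1, and equals 1 for point masses and for the uniform law. If some coefficient has square at least $1-\eta$, Hölder's inequality gives

$$\operatorname{cost}(q)\le1+2^{g/4}\eta^{3/4}. \tag{3}$$

For a law presented as a product, its cost means the product of the costs of its factors.

### Hashing one vector

Let $W$ have an arbitrary law $\mu$ on a binary vector space, and put $T=-\log\mu(W)$. The *hash bits* of $W$ are its values under a sequence of independent, uniformly random linear forms.

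Let $Z_t$ be the $\mu$-mass of the vectors sharing the first $t$ hash bits of $W$. Let $\pi_t$ be $\mu$ conditioned on that set. Define

$$p_t=\pi_t(W),\qquad M_t=2^{-t}/Z_t,$$

$$\theta=\min\{t:p_t\ge\tfrac12\},\qquad \theta^*=\min\{t:\max\pi_t\ge1-2^{-w/2}\}.$$

The sequence $p_t$ is nondecreasing. With respect to the forms and hash bits, $M_t$ is a nonnegative supermartingale with $M_0=1$. Hence

$$p_t=2^{t-T}M_t,\qquad \Pr(\sup_tM_t\ge x)\le1/x. \tag{4}$$

Given $W$, each new form halves $1/p_t-1$ in expectation. Hence

$$\mathbb E[1/p_t\mid W]\le1+2^{T-t},\qquad \mathbb E[1/M_t\mid W]\le1+2^{t-T}. \tag{5}$$

A *block* with start $t$ and length $g$ consists of hash bits $t+1,\dots,t+g$. Let $B$ be its value and $q$ its law under $\pi_t$, given the forms. Put

$$\gamma=\operatorname{cost}(q)-1,\qquad \zeta=-\log q(B)-g\,\mathbf 1\{\theta>t\}. \tag{6}$$

These measure how far the block is from being uniform before time $\theta$ and known afterwards.

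**Lemma 4.**

(a) We have $\Pr(|\theta-T|>x)\le2^{2-x}$. Except with probability $C2^{-w/2}$, we have $|\theta-T|\le w$ and $\theta\le\theta^*\le\theta+w$, and $W$ maximizes $\pi_{\theta^*}$.

(b) For every integer $a\ge0$, $\ \mathbb E(1-M_a)_+\le\Pr(T<a+w)+2^{-w/2}$.

(c) For a fixed family of disjoint blocks of length at most $g$, with set of starts $\mathcal T$,

$$\sum_{\rm blocks}\mathbb E[\gamma+\varphi(\zeta)]\le C2^g\big(\mathbb E\,2^{-\operatorname{dist}(T,\mathcal T)}\big)^{1/3}.$$

*Proof.* (a) If $\theta<T-x$, then $M_\theta\ge2^{x-1}$. If $\theta>T+x$, then $1/p_t-1>1$ at $t=\lfloor T+x\rfloor$. So (4) and (5) give the tail bound.

At time $\theta$ we have $1/p_\theta-1\le1$. After $w$ more forms, this quantity has expectation at most $2^{-w}$. Thus $\Pr(\theta^*>\theta+w)\le2^{-w/2}$. At the stopping time $\theta^*$, the maximizer differs from $W$ with posterior probability at most $2^{-w/2}$. When it equals $W$, we have $\theta\le\theta^*$.

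(b) This is the leftover hash argument [11]. The left side is the expected total variation distance of the first $a$ hash bits from uniform. Atoms of mass greater than $2^{-a-w}$ contribute at most their total mass. The image of the remaining measure has expected squared Euclidean distance at most $2^{-a-w}$ from its average. By Cauchy–Schwarz it contributes at most $2^{-w/2}$.

(c) We first show that each block satisfies

$$\mathbb E[\gamma+\varphi(\zeta)]\le C2^g\,\mathbb E\sqrt{p_t(1-p_t)}. \tag{7}$$

Condition on the first $t$ forms and bits, and write $\pi=\pi_t$. The conditional mean of $\sqrt{p_t(1-p_t)}$ is $\sigma=\sum_x\pi(x)^{3/2}(1-\pi(x))^{1/2}$.

Suppose $\max\pi<1/2$, so that $\theta>t$. Put $\chi^2=2^g\sum q^2-1$. Then

$$\mathbb E\chi^2\le2^g\sum\pi^2,\qquad \sum\pi^2\le\Big(\sum\pi^2\Big)^{3/4}\le\sum\pi^{3/2}\le\sqrt2\,\sigma.$$

The coefficient of $\sqrt q$ at the trivial character has square at least $1-\chi^2$. So (3) and Jensen's inequality give $\mathbb E\gamma\le C2^g\sigma$. The inequality $x\varphi(\log x)\le C(x-1)^2$, applied to the values of $2^gq$, gives $\mathbb E\varphi(\zeta)\le C\,\mathbb E\chi^2$.

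Suppose instead that $\max\pi=1-\eta\ge1/2$. Then $\sigma\ge c\sqrt\eta$, and (3) bounds $\gamma$. Fix a maximizer of $\pi$. If $W$ equals it, then $|\zeta|\le C\eta$. The opposite event has probability $\eta$. We always have $\varphi(\zeta)^2\le2^{g/2}q(B)^{-1/2}$, whose mean is at most $2^g$. Cauchy–Schwarz finishes the proof of (7).

Now sum (7) over the blocks. By (4), the terms with $t\le T$ contribute at most

$$C2^g\,\mathbb E\big[(\sup_tM_t)^{1/2}\,2^{-\operatorname{dist}(T,\mathcal T)/2}\big].$$

Apply Hölder's inequality and $\mathbb E(\sup_tM_t)^{3/4}\le4$. For $t>T$, (5) gives $\mathbb E[\sqrt{1-p_t}\mid W]\le2^{(T-t)/2}$. Summing this geometric series gives the same bound. ∎

### Computing with laws of small cost

**Lemma 5.** Let $q$ be a product of at most $n^C$ tabulated laws, each on at most $\log n$ bits, with $\operatorname{cost}(q)\le2^{Ck}$. In polynomial time one can construct a law $\mu$ within total variation distance $2^{-w}$ of $q$, such that the $\mu$-mass of any affine subspace is exactly computable in polynomial time.

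*Proof.* Expand $\sqrt q$ in the tensor product of the cheaper bases. Keep the coefficients of absolute value at least $\delta$. There are at most $\delta^{-2}$ of them. The discarded squared mass is at most $\delta^{1/2}\operatorname{cost}(q)$, so a choice $\delta=2^{-C'k}$ makes the Euclidean error at most $2^{-w-3}$. Note that $2^k$ is polynomial in $n$.

The retained terms can be listed one factor at a time. Partial products only decrease in absolute value, and at each stage at most $\delta^{-2}$ of them reach $\delta$.

Each basis vector is a multiple of a character restricted to a subcube. Rounding gives a rational combination $\Psi$ of polynomially many such restricted characters, with $\|\Psi-\sqrt q\|_2\le2^{-w-2}$. A fixed polynomial number of bits of precision suffices throughout.

Let $\mu=\Psi^2/\|\Psi\|_2^2$. Its distance from $q$ is at most $2^{-w}$. Expanding the square expresses the mass of an affine subspace through polynomially many character sums over affine subspaces. Each is evaluated by Gaussian elimination. ∎

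In particular, given any hash bits, we can compute the conditional $\mu$-law of any further linear form. By examining coordinates, we can also find a vector of conditional probability greater than $1/2$ whenever one exists.

## 4. Streams

A *stream of level $\rho$* uses $N_\rho$ source samples and an independent *seed* consisting of random linear forms. Its *side information* is the seed together with the $Y$-samples. It has two parts.

* **Steps** $S_0,S_1,\dots,S_U$, with $U\le C\Delta^{\rho+1}$. These are binary vectors of fixed lengths at most $n^C$. For each seed they are linear functions of the $X$-samples.
* **A predictor.** This deterministic algorithm receives the side information and reads the steps in order. Before reading $S_\tau$, it announces a law $Q_\tau$ for it, as a product of tabulated laws on at most $\log n$ bits each. The law $Q_0$ is uniform. At the end it outputs a guess of the $X$-samples.

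If a predictor would condition on an impossible event, it announces the uniform law. Its announcements therefore always define a joint law of the steps, the *predicted law*. Total variation distances between conditional laws are averaged over the side information.

For the analysis, each stream also has a *good event* $G$, deterministic numbers $\beta_\tau$, and random sequences $e_\tau,\zeta_\tau$ and $\gamma_\tau\ge0$. All four sequences vanish outside $1\le\tau\le U$, and the random ones vanish off $G$. These objects may depend on auxiliary randomness private to the stream. We write $f=e+\zeta$. Both $|\beta_\tau|$ and $|f_\tau|$ will be at most $n^C$.

**Merging.** Take $m\le L$ independent copies of a stream, and delay copy $i$ by $\delta_i=i\bmod\Delta$. For $1\le j\le J:=U+\Delta$, *lane* $W_j$ is the concatenation of the steps $S^i_{j-\delta_i}$ with $1\le j-\delta_i\le U$. Let $W_0$ be the concatenation of the steps $S_0^i$. With a bar denoting subtraction of the mean, set

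$$\xi_j=\sum_i\bar f^{\,i}_{j-\delta_i}\qquad(j\in\mathbb Z).$$

**Seminorms.** For a random sequence $x$, put $\nabla_hx_\tau=x_{\tau+h}-x_\tau$ and

$$\|x\|_*^2=\sup_{\text{periods }\mathcal I}\frac1\Delta\sum_{\tau\in\mathcal I}\operatorname{Var}x_\tau.$$

When $m=L$, each delay occurs $k$ times. Therefore independent copies $x^i$ of $x$ satisfy

$$\operatorname{Var}\sum_ix^i_{j-\delta_i}\le L\|x\|_*^2. \tag{8}$$

Let $\langle y\rangle$ be the distance from $y$ to the nearest integer. Put $\alpha_\rho=4^{-\rho}/8$ and

$$[h]_\rho=\min\Big\{1,\ \frac1\Delta+\max\Big(\frac{|h|}{\Delta^{\rho+1}},\Big\langle\frac h\Delta\Big\rangle,\dots,\Big\langle\frac h{\Delta^\rho}\Big\rangle\Big)\Big\}.$$

For $\rho=0$, only the first entry of the maximum is present.

**Proposition 6.** For each $0\le\rho\le R$ there is a stream of level $\rho$ with the properties below. For $\rho\ge1$ it is built from the merge of $L$ streams of level $\rho-1$, and its good event is contained in theirs.

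**(P1)** On $G$ the final guess is correct, and for $1\le\tau\le U$,

$$-\log Q_\tau(S_\tau)=\beta_\tau+f_\tau,\qquad \operatorname{cost}(Q_\tau)\le1+\gamma_\tau.$$

**(P2)** Let $\eta_\rho$ be $\Pr(G^c)$ plus the total variation distance between the true and predicted laws. Then $\eta_\rho$ is negligible.

**(P3)** For every period $\mathcal I$ and every $h\ge1$,

$$\sum_{\tau\in\mathcal I}\mathbb E\big[\gamma_\tau+\varphi(\zeta_\tau)+\varphi(\nabla_he_\tau/\sqrt h)\big]\le C.$$

**(P4)** For every integer $h$, $\ \|\nabla_hf\|_*\le B_\rho K_\rho[h]_\rho^{\alpha_\rho}$. Here $B_\rho\le4B_0$, and $B_0$ is absolute.

**(P5)** Define the *remainder* $r$ by

$$f_\tau=\mathbf 1_G\,\xi_{\lceil\tau/\Delta\rceil}/\Delta+r_\tau,$$

where $\xi$ belongs to the underlying merge, and $\xi=0$ at level 0. Then

$$|r_\tau|\le w^2K_\rho^{1/2},\qquad \|\nabla_1r\|_*\le C/\sqrt\Delta,\qquad \|\nabla_hr\|_*\le CK_\rho^{3/4}[h]_\rho^{\alpha_\rho}.$$

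Taking $h$ large in (P4) and (P5) also bounds $\|f\|_*$ and $\|r\|_*$. The essential point is that $f$ has scale $K_\rho$, while the newly created remainder has scale at most $K_\rho^{3/4}$.

Sections 5–7 prove Proposition 6 by induction.

## 5. Level 0

Exhaustive search over $\ell=\Theta(\log^2n)$ symbols is too slow. We use a tree that passes only $\Delta$ bits along each edge.

### Construction

Place the $\ell$ symbols at the leaves of a complete binary tree. A vertex of depth $d$ has $\ell_d=2^{-d}\ell$ leaves below it. Set

$$\hat a_d=\max\{0,\lceil\ell_dH-\Delta/2\rceil\},\qquad a_d=\hat a_d-2\hat a_{d+1},$$

with $a_d=\hat a_d=0$ at the leaves. Then $0\le a_d\le\Delta$. An approximation of $H$ within $1/\ell$ serves equally well below.

Each vertex $u$ has an input $W_u$. At a leaf this is the source symbol. At an internal vertex it is the concatenation of the digests of the two children. Hash $W_u$ with fresh forms. At depth $d$, the first $a_d$ hash bits are *early*, the next $\Delta$ form the *digest*, and the next $2\Delta$ are *late*. At the root, the digest also counts as late.

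The step $S_0$ is empty. The stream lists the early bits from the deepest level up to the root, and then the late bits from the root down. A step at depth $d$ contains the next $g_d=(d+1)^2$ bits of every vertex of that depth, or fewer at the end of a phase. Thus $U\le C\Delta$.

Let $\mu_u$ be the law of $W_u$ given the side information and the early bits of the proper descendants of $u$. The predictor predicts each block of $u$ from $\mu_u$, conditioned on the preceding hash bits of $u$. Each $\mu_u$ is a table of size at most $2^{2\Delta}$, computed from the tables of the children. This takes polynomial time.

Except with probability $2\ell2^{-\Delta}$, the hash map of every vertex is injective. In that case the predictor is exact, for the following reasons. On the way up, the subtrees at a given depth are conditionally independent. On the way down, the data preceding the late bits of depth $d\ge1$ are equivalent to the digests at depth $d$ together with the early bits at depths at least $d$. So these digests are known, and the subtrees are again conditionally independent. At the end, all inputs are determined.

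### Almost all vertices are balanced

Apply Section 3 conditionally to each $\mu_u$, and write $T_u=-\log\mu_u(W_u)$. Call a vertex $u$ of depth $d$ *balanced* if

$$T_u\le a_d+3\Delta/4,\qquad\text{and}\qquad a_d=0\ \text{ or }\ T_u\ge a_d+\Delta/4.$$

We claim that

$$\Pr(u\text{ is unbalanced})\le\omega_d:=C\exp(-c2^{d/3}). \tag{9}$$

A vertex with $a$ early bits has a digest of conditional probability $Z_{a+\Delta}/Z_a$. Iterating down the tree gives

$$T_u=\iota_u-(\hat a_d-a_d)-\sum\log M_a+\sum\log p_{a+\Delta}. \tag{10}$$

Here $\iota_u$ is the sum of $\iota$ over the leaves below $u$. The two sums run over the proper descendants of $u$, each with its own value of $a$.

Expose the forms and early bits from the bottom up. This gives $\mathbb E\prod M_a\le1$. Next, condition on the source and expose the forms in the same order. By (5), each of the products

$$\prod\frac{\mathbf 1\{\text{balanced}\}}{M_a},\qquad \prod\frac{\mathbf 1\{\text{balanced}\}}{p_{a+\Delta}}$$

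has mean at most $(1+2^{-\Delta/4})^{2\ell}\le2$. Hence the probability that all proper descendants are balanced, but one of the sums in (10) exceeds $\Delta/32$ in absolute value, is at most $C2^{-\Delta/32}$.

Since $\ell_dv\le2^{-d}\Delta^2$, Chernoff's bound gives

$$\Pr(|\iota_u-\ell_dH|>\Delta/8)\le2\exp(-c\min\{2^d,t_0\Delta\}).$$

Also, $\ell_dH-\hat a_d\le\Delta/2$, and this quantity is at least $\Delta/2-1$ when $a_d>0$. For large $n$ we have $\min(1,t_0)\Delta\ge2^{d/3}$.

So by (10), the probability that $u$ is unbalanced while all its proper descendants are balanced is at most $C\exp(-c2^{d/3})$. A union bound over a lowest unbalanced vertex in the subtree of $u$ proves (9).

### Verification of the properties

Use (6) for each block. In step $\tau$, let $\zeta_\tau$ be the sum of the block variables $\zeta$, and let $1+\gamma_\tau$ be the product of the factors $1+\gamma$. Let $\beta_\tau$ be the length of the step if it is early, and 0 if it is late. Put

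$$e_\tau=\sum_{\rm blocks}g\,\mathbf 1\{\theta>t\}-\beta_\tau.$$

For a balanced vertex other than the root, all block starts are at distance at least $\Delta/4$ from $T_u$. By Lemma 4(c), the blocks of one vertex of depth $d$ therefore have total $\mathbb E[\gamma+\varphi(\zeta)]$ at most $C2^{g_d}\omega_d^{1/3}$. For the root the total is at most $C$.

The blocks in one step are independent. Put $x=\sum\mathbb E\gamma$ and $y=\sum(\mathbb E\varphi(\zeta))^{1/2}$, with sums over these blocks. Then

$$\mathbb E\gamma_\tau\le e^x-1,\qquad (\mathbb E\varphi(\zeta_\tau))^{1/2}\le e^y-1.$$

Both $x$ and $y$ are bounded by absolute constants, and $y^2\le2^d\sum\mathbb E\varphi(\zeta)$. Consequently

$$\sum_\tau\mathbb E[\gamma_\tau+\varphi(\zeta_\tau)]\le C\sum_d4^d2^{g_d}\omega_d^{1/3}\le C. \tag{11}$$

A vertex other than the root contributes to $e$ only if $\theta_u\notin[a_d,a_d+\Delta]$. By (9) and Lemma 4(a), this has probability at most $C\omega_d$. The number $n_d$ of such vertices at depth $d$ is binomial. Each contributes a sequence of total variation at most $4g_d$. Thus

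$$\Theta:=\sum_\tau|\nabla_1e_\tau|\le4+4\sum_dg_dn_d.$$

By convexity, with weights $1/((d+1)(d+2))$,

$$\mathbb E2^\Theta\le16\sup_d\exp\big(C2^d\omega_d\,2^{4g_d(d+1)(d+2)}\big)\le C.$$

Splitting $\tau$ into residue classes modulo $h$ and using superadditivity gives

$$\sum_\tau\varphi(\nabla_he_\tau/\sqrt h)\le\frac1h\sum_\tau\varphi(\nabla_he_\tau)\le\varphi(\Theta).$$

Let $G$ be the event that all hash maps are injective and $|e_\tau|,|\zeta_\tau|\le w$ for all $\tau$. Its complement has negligible probability by Markov's inequality. Set $e,\zeta,\gamma$ to zero off $G$. Then (P1)–(P3) hold.

Finally, (P3) and $|e_\tau|\le\Theta$ give $\|\nabla_hf\|_*\le C[h]_0^{1/2}$. Since $r=f$, this proves (P4) and (P5).

## 6. Properties of a merge

Assume Proposition 6 up to level $\rho$, and merge $m\le L$ streams of that level. Fix any integers $t_j$ with

$$\Big|t_j-\sum_i(\beta_{j-\delta_i}+\mathbb Ef_{j-\delta_i})\Big|\le2. \tag{12}$$

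Given the earlier lanes, the predictors of the copies announce a product law $q_j$ for lane $j$. Let $C_1$ be a large absolute constant. If $\operatorname{cost}(q_j)\le2^{C_1k}$, let $\mu_j$ be the approximation from Lemma 5. Otherwise let $\mu_j$ be uniform. It suffices to perform this test within a factor of two. Let $\mu_0$ be uniform.

Define *model lanes* $\widehat W_0,\dots,\widehat W_J$ by sampling successively from these laws, given the side information. Put $T_j=-\log\mu_j(\widehat W_j)$.

**Lemma 7.** The model lanes can be coupled with the true lanes so that the following hold, except with probability $CL\eta_\rho+\nu$. Here $\nu$ is negligible and independent of $\rho$.

1. All copies are good, and $\widehat W=W$.
2. $|T_j-t_j-\xi_j|\le3$ for $1\le j\le J$.
3. $|\xi_i-\xi_j|\le(\Delta/4)\sqrt{|i-j|}$ for all integers $i,j$.
4. $|\xi_j|\le w^3\sqrt m\,K_\rho$ for all $j$.

Moreover, $\mathbb E(\xi_{j+1}-\xi_j)^2\le Ck$.

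*Proof.* Each delay occurs at most $k$ times. By (P3) and independence,

$$\mathbb E\prod_i(1+\gamma^i_{j-\delta_i})\le e^{Ck}.$$

So the cost test passes for all true lanes, except with probability $m\eta_\rho+J2^{-k}$. The law generated by the $q_j$ is within $m\eta_\rho$ of the true law. While the test passes, replacing $q_j$ by $\mu_j$ changes the law by at most $2^{-w}$ per lane. A maximal coupling gives item 1.

If the test passes, the set where $\mu_j/q_j\notin[1/2,2]$ has $\mu_j$-mass at most $3\cdot2^{-w}$. Together with (P1) and (12), this gives item 2.

For item 3, split $(\xi_{j+h}-\xi_j)/\sqrt h$ into one sum of $e$-increments and two sums of $\zeta$-terms. By (2) and (P3), each has log moment generating function at most $Ckt^2$ for $|t|\le c$. So each exceeds $\Delta/12$ in absolute value with probability at most $2e^{-c\Delta^2/k}=2e^{-cw}$. A union bound over $0\le j<j+h\le J+1$ suffices, since $\xi$ vanishes outside $[1,J]$. The variance bound also follows from (P3).

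For item 4, apply (P5) repeatedly. When all copies are good, so are all their constituent streams, and

$$\xi_j=\sum_{i=0}^\rho\Delta^{i-\rho}\sum_{u\text{ of level }i}\bar r^{\,u}_{\tau_u(j)}+(\text{a negligible constant}). \tag{13}$$

The inner sum runs over the $m_i=mL^{\rho-i}$ constituent streams of level $i$, which are independent. The deterministic index $\tau_u(j)$ is obtained from $j$ by alternately subtracting a delay and applying $\tau\mapsto\lceil\tau/\Delta\rceil$. The negligible constant collects the centering errors $\mathbb E[\xi\mathbf 1_G]=-\mathbb E[\xi\mathbf 1_{G^c}]$. By (1),

$$\Delta^{i-\rho}\sqrt{m_i}=\sqrt m\,K_\rho/K_i. \tag{14}$$

By Hoeffding's inequality and (P5), outside an event of negligible probability, the level-$i$ term of (13) has absolute value at most

$$Cw^{5/2}K_i^{-1/2}\sqrt m\,K_\rho \tag{15}$$

for all $i,j$. Summing over $i$ gives item 4. ∎

## 7. The staggered transform

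Let $\rho\ge1$, and merge $L$ streams of level $\rho-1$. Write $K=K_\rho$.

### Construction

Put $s_j=j\Delta-t_j$ and $U'=(J+1)\Delta$. Hash each lane with fresh forms. Place hash bit number $t$ of lane $j$ in step $s_j+t$. Bits with $s_j+t\le0$ go into step 0, together with $W_0$. Bits with $s_j+t>U'$ are discarded. The recursion $U'=(U+\Delta+1)\Delta$ keeps $U'\le C\Delta^{\rho+1}$ uniformly in $\rho$.

The predictor maintains a *current lane* $j$, initially 1. In step $\tau\ge1$ it predicts the bits independently:

* A bit of an earlier lane is computed from that lane's accepted value.
* A bit of a later lane is predicted to be uniform.
* The bit of lane $j$ is predicted from $\mu_j$, conditioned on the preceding hash bits of that lane.

After reading step $\tau$, it checks whether $\tau\ge s_j$ and some vector has conditional $\mu_j$-probability at least $1-2^{-w/2}$. If so, it accepts that vector as lane $j$, feeds it to the predictors of the copies, and moves to lane $j+1$. At the end it outputs their guesses.

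### Correctness: (P1) and (P2)

Apply Section 3 to the model lanes. Let $\mathcal F_{j-1}$ be generated by the side information of the copies, the model lanes before $j$, and the forms of those lanes. Given $\mathcal F_{j-1}$, the vector $\widehat W_j$ has law $\mu_j$ and its forms are fresh. Define

$$x_j=s_j+\theta_j,\qquad y_j=s_j+\theta_j^*,\qquad a_j=(y_{j-1}-s_j)_+,\qquad x_0=y_0=0.$$

Call lane $j$ *successful* if the high-probability conclusions of Lemma 4(a) hold for it, if $y_j\le U'$, and if

$$\Delta/2\le x_j-x_{j-1}\le3\Delta/2.$$

Let $\mathcal S$ be the event that all lanes are successful. On $\mathcal S$ we have $y_{j-1}<x_j\le y_j$. When run on the stream computed from $\widehat W$, the predictor therefore treats lane $j$ as current exactly during $(y_{j-1},y_j]$, and accepts its correct value.

Put $z_j=\theta_j-t_j$ for $1\le j\le J$, and $z_j=0$ otherwise. Extend $x_j=j\Delta+z_j$ to all integers $j$. Let $G'$ be the event that the conclusions of Lemma 7 hold and those of Lemma 4(a) hold for every lane. On $G'$,

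$$|z_j-\xi_j|\le w+3,\qquad |z_i-z_j|\le(\Delta/2)\sqrt{|i-j|}. \tag{16}$$

Hence $G'\subseteq\mathcal S$.

We next compare the predicted law with the law of the stream computed from $\widehat W$. On $\mathcal S$, the first $a_j$ bits of lane $j$ are predicted to be uniform. So the predicted probability of that stream is

$$\mu_0(\widehat W_0)\prod_{j\ge1}2^{-a_j}\frac{Z_{j,\theta_j^*}}{Z_{j,a_j}}\ \ge\ \prod_{j\ge0}\mu_j(\widehat W_j)\prod_{j\ge1}M_{j,a_j}.$$

For fixed side information, the map from model lanes to streams is injective on $\mathcal S$, because the predictor inverts it. The total variation distance between the two laws is therefore at most

$$\Pr(\mathcal S^c)+\sum_j\mathbb E\big[\mathbf 1\{\text{lanes before }j\text{ succeed}\}(1-M_{j,a_j})_+\big]. \tag{17}$$

Both $a_j$ and the indicator are $\mathcal F_{j-1}$-measurable, and the integrand vanishes if $a_j=0$. If $a_j>0$ and all lanes through $j$ succeed, then

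$$T_j\ge x_j-s_j-w\ge a_j+\Delta/2-2w\ge a_j+w.$$

Thus the events "lanes before $j$ succeed, $a_j>0$, and $T_j<a_j+w$" are disjoint subsets of $\mathcal S^c$. By Lemma 4(b), expression (17) is at most $2\Pr(\mathcal S^c)+J2^{-w/2}$.

On $G'$, let $\gamma_\tau,\zeta_\tau$ be the variables (6) of the current lane's bit in step $\tau$, or zero if there is no such bit. Define

$$F(\tau)=\min\{j\in\mathbb Z:x_j\ge\tau\},\qquad e_\tau=\lceil\tau/\Delta\rceil-F(\tau).$$

This sequence vanishes outside $[1,U']$. Inside that range,

$$-\log Q_\tau(S_\tau)=\#\{1\le j\le J:s_j<\tau\le x_j\}+\zeta_\tau=\beta_\tau+e_\tau+\zeta_\tau,$$

where $\beta_\tau=\#\{1\le j\le J:s_j<\tau\}-\lceil\tau/\Delta\rceil+1$. Known bits and uniform bits have cost 1.

Let $G$ be the part of $G'$ on which $|\zeta_\tau|\le w$ for all $\tau$, and set the random sequences to zero off $G$. By Lemma 4(c) and Markov's inequality, $G'\setminus G$ has negligible probability. This proves (P1), and gives

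$$\eta_\rho\le CL\eta_{\rho-1}+\nu',$$

with $\nu'$ negligible and independent of $\rho$. Since $(CL)^R\le n^2$, property (P2) holds uniformly over all levels.

### Local bounds: (P3)

On $G$, lane $j$ can be current during a period $\mathcal I$ only if all earlier lanes succeed and $x_{j-1}$ is within $2\Delta$ of $\mathcal I$. This condition is $\mathcal F_{j-1}$-measurable. By the spacing of successful lanes, it holds for at most $C$ indices $j$. Given $\mathcal F_{j-1}$, Lemma 4(c) bounds the total mean of $\gamma+\varphi(\zeta)$ over lane $j$ by $C$. This proves (P3) for $\gamma$ and $\zeta$.

On $G$, consecutive points $x_j$ are between $\Delta/2$ and $3\Delta/2$ apart. Therefore

$$|e_\tau-z_{F(\tau)}/\Delta|\le C,\qquad 0\le F(\tau+h)-F(\tau)\le2h/\Delta+1. \tag{18}$$

For $h\ge\Delta$, (16) and (18) give $|\nabla_he_\tau|\le C\sqrt{h/\Delta}$. Each of the $\Delta$ terms $\varphi(\nabla_he_\tau/\sqrt h)$ is then at most $C/\Delta$.

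For $h<\Delta$, the increment $\nabla_he_\tau$ is bounded by $C$, and it is nonzero for at most $Ch$ values of $\tau$ in a period. Each nonzero term is at most $C/h$.

This proves (P3), with a constant that does not depend on the constant at the previous level.

### The remainder: (P5)

By (1), (8) and (P4) at level $\rho-1$,

$$\|\xi_j\|_{L^2}\le C\Delta K,\qquad \|\xi_{j+h'}-\xi_j\|_{L^2}\le B_{\rho-1}\Delta K[h']_{\rho-1}^{\alpha_{\rho-1}}.$$

If $|h'-h/\Delta|\le1$, then $[h']_{\rho-1}\le2[h]_\rho$. Hence

$$\big\|\xi_{\lceil(\tau+h)/\Delta\rceil}-\xi_{\lceil\tau/\Delta\rceil}\big\|_{L^2}\le2^{\alpha_{\rho-1}}B_{\rho-1}\Delta K[h]_\rho^{\alpha_{\rho-1}}. \tag{19}$$

Write $j=\lceil\tau/\Delta\rceil$ and $r=r'+\zeta$, where $r'_\tau=\mathbf 1_G(e_\tau-\xi_j/\Delta)$.

*Size.* On $G$, (16) and (18) give $|e_\tau-z_j/\Delta|\le C+\frac12\sqrt{|e_\tau|}$. It follows that

$$|j-F(\tau)|\le C(1+|\xi_j|/\Delta),\qquad |r'_\tau|\le C\big(1+\sqrt{|\xi_j|/\Delta}\big). \tag{20}$$

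By item 4 of Lemma 7, $|\xi_j|\le w^3\Delta K$ on $G$. This gives the first bound of (P5). From (20) we also get $\mathbb E(r'_\tau)^4\le CK^2$.

*Adjacent increments.* On $G$, the sequence $\xi_{\lceil\tau/\Delta\rceil}/\Delta$ changes once per period, by at most $1/4$. Together with (P3), this gives $\|\nabla_1r\|_*\le C/\sqrt\Delta$.

*General increments.* We show that $r'$ is usually a pure rounding error. On $G\cap\{|\xi_j|\le w^{1/4}\Delta\}$, both $F(\tau)$ and $F(\tau)-1$ are within $Cw^{1/4}$ of $j$. Put

$$\sigma_j=\max_{|i-j|\le Cw^{1/4}}|z_i-\xi_j|.$$

On $G$ we have $|z_i-\xi_i|\le|\theta_i-T_i|+3$ for $1\le i\le J$. By the triangle inequality, the tail bound in Lemma 4(a), and the variance bound in Lemma 7,

$$\mathbb E[\mathbf 1_G\sigma_j]\le Cw^{1/4}\sqrt k=C\Delta w^{-1/4}.$$

The inequalities $x_{F-1}<\tau\le x_F$, with $F=F(\tau)$, imply

$$\lceil(\tau-z_F)/\Delta\rceil\le F\le\lceil(\tau-z_{F-1})/\Delta\rceil.$$

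So on the event above,

$$F(\tau)=\lceil(\tau-\xi_j)/\Delta\rceil \tag{21}$$

unless $\tau-\xi_j$ is within $\sigma_j$ of a multiple of $\Delta$. For each $j$, this exception concerns at most $2\sigma_j+1$ values of $\tau$. Also, $\Pr(|\xi_j|>w^{1/4}\Delta)\le CKw^{-1/4}$. Averaged over any period, the probability that $G$ holds and (21) fails is therefore at most

$$CKw^{-1/4}\le CK\Delta^{-1/8}\le CK[h]_\rho^{\alpha_{\rho-1}}.$$

Let $\psi(x)=\lceil x\rceil-x$. When $G$ and (21) hold,

$$r'_\tau=\psi(\tau/\Delta)-\psi((\tau-\xi_j)/\Delta).$$

For all real $x,y$ and every period $\mathcal I$,

$$\frac1\Delta\sum_{\tau\in\mathcal I}|\psi(\tau/\Delta+x)-\psi(\tau/\Delta+y)|\le C\big(\langle x-y\rangle+1/\Delta\big).$$

Split $\mathcal I$ into at most three intervals on which both $\lceil\tau/\Delta\rceil$ and $\lceil(\tau+h)/\Delta\rceil$ are constant. Using (19), we obtain

$$\frac1\Delta\sum_{\tau\in\mathcal I}\mathbb E\min\{1,|\nabla_hr'_\tau|\}\le CK[h]_\rho^{\alpha_{\rho-1}}.$$

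Now use $x^2\le(1+x^2)\min\{1,|x|\}^{1/2}$, Cauchy–Schwarz, and the fourth moment bound. They give

$$\|\nabla_hr'\|_*^2\le CK^{3/2}[h]_\rho^{\alpha_{\rho-1}/2}.$$

Since $\alpha_\rho=\alpha_{\rho-1}/4$ and $\|\zeta\|_*\le C/\sqrt\Delta$, this proves (P5).

### Closing the induction: (P4)

Combine (19) with (P5). The factor $\mathbf 1_G$ causes only a negligible error. We get (P4) with

$$B_\rho=2^{\alpha_{\rho-1}}B_{\rho-1}+CK_\rho^{-1/4}.$$

The constant $C$ here is absolute, because $B_{\rho-1}\le4B_0$. Since $\sum_i\alpha_i<1$,

$$B_\rho\le2\Big(B_0+C\sum_{i\ge1}A^{-i/8}\Big)\le4B_0$$

for large $A$. This completes the proof of Proposition 6. ∎

## 8. The code

Merge $m=\lfloor n/N_R\rfloor\le L$ streams of level $R$. This uses $N=mN_R\in[n/2,n]$ source symbols. Put $\Lambda=\ln(4/\varepsilon)$.

A union bound over the lanes would lose a factor $\sqrt{\log n}$. We avoid this loss by Dudley's chaining method.

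**Lemma 8.** Except with probability $\varepsilon/4$ plus a negligible quantity,

$$\max_j|\xi_j|\le\Gamma:=C\sqrt{m\Lambda}\,K_R.$$

*Proof.* Use (13) with $\rho=R$. By (15), the levels with $K_i\ge w^5$ contribute at most $C\sqrt m\,K_R$ in total, except with negligible probability.

Consider a level with $K_i<w^5$. Then $i\le C\log w<R$, so $m_i=n^{1-o(1)}$. The remainders at this level are bounded by $w^5$. The streams of level $i$ form complete merges of $L$ copies, so (8) applies to them. Let $\delta_u$ be the delay of stream $u$ in its merge, and define

$$\Xi_i(\tau)=\sum_{u\text{ of level }i}\bar r^{\,u}_{\tau-\delta_u},\qquad 1\le\tau\le C\Delta^{i+1}.$$

The index $\tau_u(j)+\delta_u$ is common to all streams in one merge. It is within 3 of $\lceil j/\Delta^{R-i}\rceil$, since each earlier delay and rounding error is divided by $\Delta$ at every further level.

Hence the inner sum in (13) differs from $\Xi_i(\lceil j/\Delta^{R-i}\rceil)$ by a centered independent sum of variance at most $9m_i\|\nabla_1r\|_*^2\le Cm_i/\Delta$. By Bernstein's inequality, this difference is at most $\sqrt{m_i}$ for all $j$, except with negligible probability.

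It remains to bound $\max_\tau|\Xi_i(\tau)|$. For $s=0,\dots,\log\Delta$, partition the indices $\tau$ according to the dyadic cube of side $2^{-s}$ containing

$$\big(\tau/\Delta^{i+1},\ \tau/\Delta\bmod1,\ \dots,\ \tau/\Delta^i\bmod1\big).$$

Add one last stage consisting of singletons. Stage $s$ has at most $C2^{s(i+1)}$ classes. Choose a representative of each class, and link it to the representative of the enclosing class at the previous stage.

The endpoints of a link at stage $s$ differ by some $h$ with $[h]_i\le C2^{-s}$. By (8) and (P5), the increment of $\Xi_i$ along the link has standard deviation at most $C\sqrt{m_i}\,K_i^{3/4}2^{-s\alpha_i}$. At stage 0, the same bound holds for the values of $\Xi_i$ themselves.

Put $\Lambda_{s,i}=\Lambda+C(s+1)(i+1)$. Apply Bernstein's inequality and a union bound over all links, stages and levels under consideration. Except with probability $e^{-\Lambda}$, every such increment or initial value is at most

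$$C\sqrt{m_i}\,K_i^{3/4}2^{-s\alpha_i}\sqrt{\Lambda_{s,i}}+Cw^5\Lambda_{s,i}.$$

Sum along each chain. The second terms total $n^{o(1)}\le\sqrt{m_i}$. For the first terms, use

$$\sum_s2^{-s\alpha_i}\sqrt{s+1}\le C\alpha_i^{-3/2}\le C8^i.$$

We obtain

$$\max_\tau|\Xi_i(\tau)|\le C\sqrt{m_i\Lambda}\,K_i^{3/4}\,8^i\sqrt{i+1}.$$

By (14), these levels contribute to (13) at most

$$C\sqrt{m\Lambda}\,K_R\sum_{i\ge0}A^{-i/8}\,8^i\sqrt{i+1}.$$

The series is bounded by an absolute constant once $A^{1/8}\ge16$. ∎

### Proof of Proposition 3

**Encoder.** Send $W_0$ and, for each $1\le j\le J$, send $t_j+\lceil\Gamma\rceil+3w$ fresh hash bits of $W_j$. This is a linear function of the source.

**Decoder.** For $j=1,\dots,J$, compute $\mu_j$ from the lanes already decoded. Condition it on the received hash bits, and take the more likely value of each coordinate. Feed the result to the predictors, and finally output their guesses.

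**Error probability.** Suppose the conclusions of Lemmas 7 and 8 hold, and those of Lemma 4(a) hold for every model lane. Then lane $j$ receives at least $T_j+2w\ge\theta_j^*$ hash bits. Its true value has conditional probability greater than $1/2$, so it is decoded correctly. By (P1), the source is recovered. The failure probability is at most $\varepsilon/4$ plus a negligible quantity.

**Length.** The model law of the lanes is within negligible distance of their true conditional law. So, except with negligible probability, the model probability of $W$ is at least half its true conditional probability. The latter is at least $P(X^N|Y^N)$, since $W$ is a function of $X^N$ and the seed.

Regularity gives $\operatorname{Var}\iota\le2v$. By Chebyshev's inequality, with probability at least $3/4$,

$$\operatorname{length}(W_0)+\sum_{j=1}^JT_j\le NH+C\sqrt{Nv}.$$

With probability at least $3/4$, we also have $t_j\le T_j+\Gamma+3$ for every $j$. These two events intersect. The number of transmitted bits, which is deterministic, is therefore at most

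$$NH+C\sqrt{Nv}+J(2\Gamma+4w).$$

For large $n$ we have $w\le K_R$. Since $J\le C\Delta^{R+1}$ and $\Delta^2\le2v\ell$,

$$J(2\Gamma+4w)\le C\Delta^{R+1}A^{R/2}\sqrt{m\Lambda}=C\sqrt{m\Delta^2L^R\Lambda}\le C\sqrt{Nv\Lambda}.$$

This is the required bound.

**Running time.** There are at most $2n$ constituent streams over all levels. Each predictor is run once, without backtracking. Apart from running its constituents, it makes polynomially many table computations and calls to Lemma 5. The rounding in that lemma keeps bit lengths from growing across levels. The total time is polynomial, with an exponent that depends only on the absolute constant $A$.

**Construction.** Apart from the random forms, we need only integers $t_j$ satisfying (12). One list serves all copies at a given level. We find these lists level by level.

Simulate the merge with fresh source samples and seeds, and record $-\log q_j(W_j)$. When all copies are good, this equals the target in (12) plus $\xi_j$. The variable $\xi_j$ is centered and bounded by $n^C$. By Hoeffding's inequality, averaging $n^{C'}$ simulations and rounding gives (12) for every $j$ and every level, except with probability $n^{-10}$. This includes the negligible probability that some simulated copy is not good.

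Finally, draw the seed of the actual code independently. If the estimation fails and the output would be too long, truncate it and count this as an error. The total averaged error probability is at most $\varepsilon$. This proves Proposition 3, and hence Theorems 1 and 2. ∎
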